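# Closing and connecting pseudo-orbits of retarded functional differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask which pseudo-orbits of a retarded functional differential equation (RFDE) can be turned into solutions by a $C^1$-small change of the equation. Consider a compact invariant set on which the semiflow is one-to-one and the equilibria and periodic orbits are hyperbolic. We show that a periodic orbit can be created near any of its chain recurrent points, and that any two points joined by pseudo-orbits can be nearly joined by a solution. The perturbation is a function of finitely many discrete delays, none longer than the original one. No finite-dimensional reduction is assumed. We deduce the general density theorem for RFDEs: for a generic equation, equilibria and periodic orbits are dense in the chain recurrent set.

## 1 Introduction

Much of the qualitative theory of differential equations rests on knowing what a small change of the equation can achieve. For the RFDE
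$$\dot x(t)=F(x_t),\qquad x_t\in C=C([-1,0],\mathbb R^n),\tag{1.1}$$
this question has a special difficulty. The phase space is infinite-dimensional, while a perturbation of $F$ acts in only $n$ directions.

Near an equilibrium, the restriction is less severe than it looks. Faria and Magalhães [FM] studied which ordinary differential equations can be realized on center manifolds. Buono and LeBlanc [BL] proved that any finite part of the spectrum has a versal unfolding made of discrete delays. Near periodic orbits, Mallet-Paret [MP] proved that hyperbolicity is generic.

The global question is whether perturbations of $F$ can also control recurrence. On compact manifolds, this is the subject of Pugh's closing lemma and general density theorem [P], Hayashi's connecting lemma [Ha], and the connecting lemma for pseudo-orbits of Bonatti and Crovisier [BC]. Wen [W] extended the closing lemma to nonsingular endomorphisms. For semiflows on Hilbert spaces, Lian and Young [LY] found periodic orbits without perturbation, under assumptions on Lyapunov exponents. The lack of a closing lemma in infinite dimensions has been pointed out in recent work on delay equations [A, AR]. Our purpose is to prove one for RFDEs, in the strong form that applies to pseudo-orbits.

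Let $\mathcal X$ be the Banach space of $C^1$ maps $F:C\to\mathbb R^n$ that are bounded and have bounded derivative, with the $C^1$ norm. Let $\Phi_t$ be the semiflow of (1.1); see [HV] for the general theory. A *critical element* is an equilibrium or a periodic orbit.

A *pseudo-orbit* is a curve made of finitely many pieces of orbits. It is a *$\zeta$-pseudo-orbit* if its jumps have size at most $\zeta$ and occur at least one time unit apart. Let $K$ be compact and invariant, that is, $\Phi_tK=K$. We write $p\dashv_K q$ if, for every $\zeta>0$, some $\zeta$-pseudo-orbit in $K$ of duration at least $1$ leads from $p$ to $q$. The point $p$ is *chain recurrent in $K$* if $p\dashv_K p$. We use two hypotheses:

* **(H1)** each $\Phi_t$ is one-to-one on $K$;
* **(H2)** the critical elements contained in $K$ are hyperbolic.

We have two main results.

**Theorem 1.1.** *Let $F\in\mathcal X$, let $K$ be a compact invariant set satisfying (H1) and (H2), and let $p\dashv_K q$. For every $\varepsilon>0$ there is a map*
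$$G(\phi)=g(\phi(-\tau_1),\dots,\phi(-\tau_m)),\qquad 0\le\tau_j\le1,\qquad \|G\|_{\mathcal X}<\varepsilon,$$
*such that $\dot z=(F+G)(z_t)$ has an orbit segment which starts within $\varepsilon$ of $p$, ends within $\varepsilon$ of $q$, and stays within $\varepsilon$ of $K$. If $p=q$, this segment can be taken to be a whole periodic orbit, which is constant only if $p$ is an equilibrium.*

**Theorem 1.2.** *There is a residual set $\mathcal R\subset\mathcal X$ such that the following hold for every $F\in\mathcal R$, every compact invariant set $K$, and every neighborhood $W$ of $K$.*

1. *$K$ satisfies (H1) and (H2).*
2. *Every chain recurrent point of $K$ is an equilibrium or a limit of points on hyperbolic periodic orbits contained in $W$.*
3. *If $p\dashv_K q$, then (1.1) has orbit segments in $W$ that start arbitrarily close to $p$ and end arbitrarily close to $q$.*

In particular, on the global attractor of a generic dissipative RFDE, the chain recurrent set, the nonwandering set and the closure of the critical elements coincide. Both theorems concern the $C^1$ topology, and the number of delays in $G$ depends on $\varepsilon$.

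Our strategy is the following. In finite dimensions, a jump can be divided exactly into much smaller jumps spread along an orbit segment. Here we can do this only up to a small residue (Section 3), and the residue must be removed further along the pseudo-orbit. We therefore place suitable segments, called towers, throughout $K$ (Section 4). We then steer the pseudo-orbit and erase its loops in a single pass, so that boundedly many strands come near each remaining jump (Section 5). A second erasure isolates the jumps, which can then be realized by a function of delays (Section 6). Section 7 treats generic equations, and Section 8 gives two applications.

The spreading of jumps goes back to Pugh, the two successive erasures to Hayashi, and the use of towers to Bonatti and Crovisier. The weights in Section 3 were suggested by those of Lewis [Le] and Forster [Fo] in finite-dimensional convexity.

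## 2 The semiflow on a Hilbert space

In Sections 2–6 we fix $F$ and $K$ as in Theorem 1.1. We write $\|\cdot\|$ for the norm of $C$, and let $H=H^1([-1,0],\mathbb R^n)$ have the norm
$$|\phi|^2=|\phi(0)|^2+\int_{-1}^0|\phi'|^2.$$
Then $\|\phi\|\le\sqrt2\,|\phi|$. Gronwall's inequality gives a constant $\kappa\ge\max(1,\sup\|DF\|)$ such that
$$|\Phi_t\phi-\Phi_t\psi|\le e^{\kappa t}|\phi-\psi|,\qquad |\Phi_1\phi-\Phi_1\psi|\le e^{\kappa}\|\phi-\psi\|.\tag{2.1}$$
Solutions are $C^2$ after time $1$, and the map $(t,\phi)\mapsto\Phi_t\phi$ is $C^1$ from $(2,\infty)\times H$ to $H$.

The set $K$ is compact in $H$, and it has finite Hausdorff dimension because $D\Phi_t$ is compact for $t\ge1$ [Ma]. By (H1), $\Phi$ is a flow on $K$. Compactness also gives the following form of (H1): if $\phi,\psi$ are close to $K$ and $\Phi_t\phi$ is close to $\Phi_t\psi$ for a bounded $t$, then $\phi$ is close to $\psi$. Distances are measured in $H$ unless otherwise stated.

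**Lemma 2.1.** *For every $\gamma>0$ there is an integer $d$ with the following property. For all $\phi\in H$ and $t\ge1$, some subspace $V$ of dimension at most $d$ satisfies $\operatorname{dist}(D\Phi_t(\phi)\xi,V)\le e^{-\gamma t}|\xi|$ for all $\xi$.*

*Proof.* For $1\le t\le2$, the operator $D\Phi_t(\phi)$ is the inclusion $H\to C$ followed by an operator $C\to H$ of uniformly bounded norm. The inclusion is a norm limit of operators of finite rank. Hence the singular values of $D\Phi_t(\phi)$ are bounded by a fixed sequence $\sigma_j\to0$.

For general $t$, the derivative is a product of $\lfloor t\rfloor$ such operators. The product of the first $d$ singular values is submultiplicative, so the $d$-th singular value is at most $(\sigma_1\cdots\sigma_d)^{\lfloor t\rfloor/d}$. Take $d$ large. ∎

## 3 Steering along an orbit segment

Given a step $h\ge3$ and a length $\ell$, put $N=\lfloor \ell/(2h)\rfloor$ and
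$$A_k=A_k(a)=D\Phi_{\ell-kh}(\Phi_{kh}a),\qquad 0\le k\le N.$$
A small jump $\psi$ at time $kh$ on the orbit of $a$ moves the position at time $\ell$ by about $A_k\psi$. The next result produces a norm whose unit ball can be reached by very small jumps. It is essential that $d$ does not depend on $h$ or $\theta$.

**Proposition 3.1.** *For every $\nu>0$ there is an integer $d$ with the following property. Let $h\ge3$ and $0<\theta<1$, let $\ell$ be sufficiently large, and put $\eta=e^{-\nu\ell}$. Near $K$ there are continuous functions $\mu_0,\dots,\mu_{N-1}$ with values in $(0,e^{\kappa\ell}]$, and with $\mu_0\ge1$, such that the norms*
$$|v|_a=|\Sigma^{-1/2}v|,\qquad \Sigma=\eta^2I+\sum_{k<N}\mu_k(a)A_kA_k^*,$$
*have these properties.*

1. *For $k<N$, we have $|A_{k+1}\xi|_a\le\theta e^{-\kappa h}\mu_k^{-1/2}|\xi|$ and $|A_k\xi|_a\le\theta\mu_k^{-1/2}|\xi|$.*
2. *There is a subspace $V_a$ of dimension at most $d$ such that, for $k\le N$, the $|\cdot|_a$-distance from $A_k\xi$ to $V_a$ is at most $e^{-\kappa\ell}|\xi|$.*
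3. *For each $v\in H$, the vectors $\psi_k=\mu_kA_k^*\Sigma^{-1}v$ satisfy*
$$|\psi_k|\le\theta\sqrt{\mu_k}\,|v|_a,\qquad \Big|\sum_{j\le k}A_j\psi_j\Big|_a\le|v|_a,\qquad \Big|v-\sum_{k<N}A_k\psi_k\Big|\le\eta|v|_a.$$

*Proof.* Apply Lemma 2.1 to $A_N$ with $\gamma=2\nu+3\kappa$. Each $A_k$ is $A_N$ composed on the right with an operator of norm at most $e^{\kappa\ell/2}$. Since $|v|_a\le e^{\nu\ell}|v|$, statement 2 holds for every choice of nonnegative weights.

Fix $a\in K$. Put $\alpha=\frac12\theta^2e^{-2\kappa h}$ and $\beta_k=\|\Sigma^{-1/2}A_k\|^2$. Each $\beta_k$ is nonincreasing in every weight, and $\beta_k\le e^{2\kappa h}\beta_{k+1}$.

We first bound $\sum\mu_k\beta_k$ for $\mu\in[0,e^{\kappa\ell}]^N$. The operators $B_k=\sqrt{\mu_k}\,\Sigma^{-1/2}A_k$ satisfy $\sum B_kB_k^*\le I$. Let $\Pi$ be the orthogonal projection onto $\Sigma^{-1/2}V_a$. Taking traces gives $\sum\|\Pi B_k\|^2\le d$, while statement 2 gives $\|(I-\Pi)B_k\|^2\le e^{-\kappa\ell}$. Hence
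$$\sum_{k<N}\mu_k\beta_k\le d+1.\tag{3.1}$$

Now maximize $\sum\mu_k$ over the compact set of $\mu\in[0,e^{\kappa\ell}]^N$ satisfying $\mu_k\beta_{k+1}\le\alpha$ for all $k$. Increasing one weight cannot violate the constraints on the others. So, at a maximum, each $k$ satisfies $\mu_k=e^{\kappa\ell}$ or $\mu_k\beta_{k+1}=\alpha$. In particular, $\mu_k>0$.

If the first alternative holds for some $k$, then $\beta_1\le e^{\kappa\ell}\beta_{k+1}\le\alpha$. Otherwise $\beta_k/\beta_{k+1}=\mu_k\beta_k/\alpha$ for all $k$. By (3.1) and the inequality of the means,
$$\beta_1\le\beta_N\Big(\frac{d+1}{\alpha(N-1)}\Big)^{N-1}\le e^{2(\nu+\kappa)\ell}\Big(\frac{d+1}{\alpha(N-1)}\Big)^{N-1}.$$
This is less than $\alpha$ for large $\ell$. In both cases $\beta_1\le\alpha$, and therefore $\mu_0\ge1$.

Since $\Sigma\ge\eta^2I$, the same weights satisfy $\mu_kA_{k+1}A_{k+1}^*\le2\alpha\Sigma$ at all points near $a$. These inequalities are preserved by convex combinations of weights. A partition of unity thus gives continuous weights satisfying statement 1.

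The first estimate in statement 3 is the adjoint of the second estimate in statement 1. The other two follow from $0\le\sum_{j\le k}\mu_jA_jA_j^*\le\Sigma$ and $v-\sum A_k\psi_k=\eta^2\Sigma^{-1}v$. ∎

## 4 Construction of towers

Fix $\varepsilon>0$ and two points $p,q\in K$ that do not lie on critical elements. The constants are chosen in the following order.

Let $D\ge0$ be an integer such that $K$ has zero $(D+1)$-dimensional Hausdorff measure. Put $c_0=6(D+1)$ and $\nu=3c_0(\kappa+1)+1$, and take $d$ from Proposition 3.1. Set
$$M=16^d,\qquad h=10M+20,\qquad \theta=(2Me^{\kappa h}\lambda^M)^{-1}.$$
Here $\lambda>1$ depends only on $\varepsilon,M,\kappa$ and is specified in Section 6. Choose $L\ge20$ so large that, for all $\ell\ge L$, Proposition 3.1 applies and
$$6(3c_0+1)e^{-L}\le\theta/4,\qquad (e^{\kappa h}+3\ell)e^{-\kappa\ell/2}\le1/20.\tag{4.1}$$
Put $T=c_0L$. Let $\Gamma$ be the union of the equilibria in $K$ and the periodic orbits in $K$ of period at most $T$. By (H2) and compactness, there are finitely many of these.

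### 4.1 Markers

The next lemma adapts the topological tower of [BC] to flows.

**Lemma 4.1.** *Let $K_0\subset K\setminus\Gamma$ be compact. There is a compact set $Y\subset\Phi_{[0,T]}K_0$ such that*

* (a) *$\Phi_tY\cap Y=\emptyset$ for $1\le t\le2L$;*
* (b) *$\Phi_{[0,T]}y$ meets $Y$ for every $y\in K_0$.*

*Proof.* Call a closed ball $B$ of $K$ *thin* if $\Phi_tB\cap B=\emptyset$ for $1\le t\le T$. All small balls centered in a given compact subset of $K\setminus\Gamma$ are thin.

We build $Y$ as a finite union of thin balls with centers $y_j$ and radii $r_j$. The functions $f_j(y)=\min_{0\le t\le T}|\Phi_ty-y_j|$ are Lipschitz. We require that, for each set $J$ of at most $D+1$ indices, the set $\{y\in K: f_j(y)=r_j\text{ for }j\in J\}$ have zero $(D+1-|J|)$-dimensional measure. By Eilenberg's inequality [Fe, 2.10.25], adding a ball preserves this requirement for almost every radius. It implies that each $y$ satisfies $f_j(y)=r_j$ for at most $D$ indices.

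Cover $K_0$ by finitely many thin balls, and treat them one at a time. Let $B$ be the next one, and suppose the current $Y$ satisfies (a). Put
$$R=\{y\in B\cap K_0: f_j(y)\ge r_j\text{ for all }j\}.$$
Property (b) already holds at the other points of $B\cap K_0$.

For $y\in R$, the segment $\Phi_{[0,T]}y$ meets at most $D$ balls of $Y$, each during a set of times of diameter less than $1$. Put $t_i=(6i-3)L$ for $1\le i\le D+1$. The segment avoids $Y$ during at least one of the intervals $[t_i-2L,t_i+2L]$. This is an open condition. Hence $R$ is a union of compact sets $R_i$ whose orbits avoid $Y$ during the $i$-th interval.

The set $Y\cup\bigcup_i\Phi_{t_i}R_i$ still satisfies (a). Indeed, $B$ is thin, and $1\le|t+t_i-t_{i'}|\le T$ for $1\le t\le2L$. Property (a) passes to a small neighborhood, so we may cover the added set by small thin balls with admissible radii. When all of $K_0$ has been treated, intersect $Y$ with $\Phi_{[0,T]}K_0$. ∎

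### 4.2 Passages near $\Gamma$

Markers cannot be placed along short periodic orbits. There we use the following shadowing lemma.

**Lemma 4.2.** *There is a constant $c_\Gamma$ such that, for each $\ell\ge L$, some neighborhood $\mathcal U$ of $\Gamma$ has the following property. Let $x:[0,t_1]\to\mathcal U\cap K$ be a $\zeta$-pseudo-orbit, and let $|\ell'-\ell|\le1$. Let $\Psi(a)$ be the position at time $\ell'$ of the pseudo-orbit from $a$ that makes prescribed jumps $\psi_k$ at the times $kh$, $k<N$.*

*Suppose that $|\Psi(a)-x(0)|\le E$, and that $E$, $\zeta$, the $\psi_k$ and $\operatorname{dist}(a,K)$ are sufficiently small. Then there is $\xi$, with $|\xi|\le c_\Gamma(E+\zeta)$, such that the orbit of $\Psi(a+\xi)$ follows all of $x$ within $c_\Gamma(E+\zeta)$, after a reparametrization of time.*

*Proof.* Let $y_0\in\Gamma$ be nearest to $x(0)$. Let $H=E^s\oplus E^c\oplus E^u$ be the invariant splitting at $y_0$, where $E^c$ is spanned by the flow direction. Choose a multiple $t_0>3$ of the period such that $D\Phi_{t_0}(y_0)$ has norm at most $1/4$ on $E^s$ and its inverse has norm at most $1/4$ on $E^u$. For an equilibrium, any large $t_0$ will do.

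Let $f$ send a point near $y_0$ to the point where its orbit meets $y_0+E^s+E^u$ after a time close to $t_0$. For an equilibrium, take $f=\Phi_{t_0}$. Then $y_0$ is a hyperbolic fixed point of $f$, with stable space $E^s\oplus E^c$. We use the maximum of the norms of the stable and unstable components, and work in a ball on which $f-Df(y_0)$ is $1/4$-Lipschitz. These choices, and the constants $c$ below, are uniform on $\Gamma$ and independent of $\ell$.

If $\mathcal U$ is small, sampling $x$ at the successive flight times gives points $x_0=x(0),x_1,\dots,x_J$ close to $y_0$ with $|x_{j+1}-f(x_j)|\le c\zeta$. By (H1), $a$ is close to $y=\Phi_{-\ell'}y_0$, so $D\Psi$ is close to $D\Phi_{\ell'}(y)$ near $a$. The latter operator has a right inverse $S$ on $E^u$, with values in the unstable space at $y$ and with $\|S\|\le c$. Thus $\omega\mapsto\Psi(a+S\omega)-\omega$ is $1/4$-Lipschitz for small $\omega\in E^u$.

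Consider the equations
$$x_0+e_0=\Psi(a+S\omega),\qquad x_{j+1}+e_{j+1}=f(x_j+e_j),\qquad e_J^u=0.$$
Solve the stable parts for $e_0^s$ and $e_{j+1}^s$, and the unstable parts for $\omega$ and $e_j^u$. This defines a $3/4$-contraction in the norm $\max(|\omega|/2,|e_0|,\dots,|e_J|)$, which moves the origin by at most $c(E+\zeta)$. Its fixed point gives $\xi=S\omega$. ∎

Choose $L'\ge L$ with $5c_\Gamma e^{-\nu L'}\le\theta$, and take $\mathcal U$ for $\ell=L'$.

We need a neighborhood of $\Gamma$ with continuous entry and exit times. Let $U$ be a compact neighborhood of $\Gamma$ in $K$ that contains no other complete orbit. The functions
$$\rho^\pm(\phi)=-\log\int_0^\infty e^{-t}\operatorname{dist}(\Phi_{\pm t}\phi,U)\,dt$$
are continuous from $K$ to $(-\infty,\infty]$, and both are infinite exactly on $\Gamma$. Inside $U$, the function $\rho^-$ increases and $\rho^+$ decreases at unit speed along orbits.

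For large $S_0$, the set $\Omega=\{\rho^-\ge S_0,\ \rho^+\ge S_0\}$ is an arbitrarily small neighborhood of $\Gamma$. On it, $\tau^-=\rho^--S_0$ is the time since entry, and $\tau^+=\rho^+-S_0$ is the time until exit. We take $\Omega\subset\mathcal U\cap\operatorname{int}U$, and require that it contain neither $\Phi_{-T-1}p$ nor $\Phi_Tq$. Conditions on $\tau^\pm$ will always refer to points of $\Omega$. If $\Gamma$ is empty, so is $\Omega$.

### 4.3 Bases and scales

Put $\Delta=L'+4T$. Choose $u>2T$ such that
$$3\Delta\,e^{3L+2T+\kappa\Delta-u}\le\theta/4,\tag{4.2}$$
and put $u'=u+T+L'+20$. Let $Y_1$ be given by Lemma 4.1 for $K_0=K\setminus\{\tau^->u,\ \tau^+>0\}$. Let
$$Y_2=\{\tau^-=u',\ \tau^+\ge2L\},\qquad \ell_1=L,\qquad \ell_2=L'.$$
The set $Y_1$ misses $\{\tau^->u+T,\ \tau^+>0\}$. Together with Lemma 4.1(a), this gives the following separation property.

**(S)** *If $\phi\in Y_i$ and $\Phi_t\phi\in Y_j$ with $t\ge0$, then either $i=j$ and $t<1$, or $t>\ell_j+10$.*

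Choose Lipschitz functions $b_i:H\to[0,1]$ equal to $1$ near $Y_i$. We take their supports so close to $Y_i$ that (S) holds for the sets $K\cap\operatorname{supp}b_i$, and that
$$\operatorname{supp}b_1\cap\{\tau^-\ge u+T+1,\ \tau^+\ge1\}=\emptyset,\qquad K\cap\operatorname{supp}b_2\subset\{|\tau^--u'|<1,\ \tau^+>2L-1\}.\tag{4.3}$$
By compactness, (S) also holds for curves that are close enough to orbits of $K$ on bounded time intervals.

Along such an orbit, the times at which $b_i>0$ fall into well separated groups of diameter less than $1$. We call these *visits of type $i$*. A visit has *mass* $m=\int b_i\,dt>0$ and *center* $m^{-1}\int t\,b_i\,dt$. There is $m_0>0$ such that every visit passing close enough to $Y_i$ has mass at least $m_0$.

A point $a$ near $K$ is a *base of type $i$* if its orbit has a visit of type $i$ centered at time $\ell_i+4$. We write $m(a)$ for the mass of that visit, and call the base *full* if $m(a)\ge m_0$. At a base of type $i$, we use Proposition 3.1 with $\ell=\ell_i$.

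Define $w=1$ on $K\setminus\Omega$, and
$$w=\exp\big(-\min(\tau^-,u')\,\min(1,\max(0,\tau^+-L-7))\big)\quad\text{on }\Omega.$$
This function is continuous and positive, and
$$w(\Phi_t\phi)\ge e^{-t}w(\phi)\qquad(\phi\in K,\ t\ge0).\tag{4.4}$$
Extend it continuously to $H$, with values in $[e^{-u'},1]$. The *scale* of a base is
$$s(a)=\delta\,w(a)\min(1,m(a)/m_0).$$
From now on $\delta\to0$, with all other constants fixed. The symbols $O$ and $o$ refer to this limit and are uniform.

**Lemma 4.3.** *Let $a,a'$ be bases within $O(\delta)$ of $K$, of types $i,j$. Suppose that*
$$|\Phi_ta-\Phi_{t'}a'|=O(s(a)+s(a'))$$
*for some $t\in[0,\ell_i+2]$ and $t'\in[0,\ell_j+2]$. Then $i=j$, $t-t'=O(\delta)$, $|a-a'|=o(1)$, and $s(a')/s(a)=1+o(1)$.*

*Proof.* The orbits of $\Phi_ta$ and $\Phi_{t'}a'$ stay $O(\delta)$-close for bounded times. They have visits centered at $\ell_i+4-t\ge2$ and $\ell_j+4-t'\ge2$. By (S), these visits have the same type and occur at essentially the same time.

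Since $b_i$ is Lipschitz and $s=O(\delta m)$, their masses and first moments differ by $O(\delta)(m(a)+m(a'))$. Hence $m(a')/m(a)=1+O(\delta)$, and the centers differ by $O(\delta)$. The remaining assertions follow from (H1) and the continuity of $w$. ∎

Under the hypotheses of the lemma, the operators $A_k$ at the two bases differ by $o(1)$. The weights $\mu_k$, and the norms $|\cdot|_a$ and $|\cdot|_{a'}$, agree up to factors $1+o(1)$.

## 5 Thinning a pseudo-orbit

Assume that $p\dashv_Kq$, and that either $p=q$ or the two points lie on different orbits. By our choice of $\Omega$ and Lemma 4.1(b), there is a full base $a_1$ of type 1 on the backward orbit of $p$. If $p=q$, put $a_*=a_1$. Otherwise, let $a_*$ be a full base of type 1 on the forward orbit of $q$.

In both cases $a_1\dashv_Ka_*$. Fix a $\delta^2$-pseudo-orbit $x:[0,t_*]\to K$ from $a_1$ to $a_*$. Its duration tends to infinity as $\delta\to0$.

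We will replace $x$ by a pseudo-orbit $Z$ containing disjoint pieces called *towers*. Tower $j$ starts at a base $a_j$ and lasts $\ell+o(1)$, where $\ell$ is the length belonging to its type. The time elapsed in a tower is the *phase*. For $k<N$, the part between phases $kh$ and $(k+1)h$ is *level $k$*. Let $y_{jk}(t)$, $t\ge0$, be the orbit of the point reached just after the jump at phase $kh$, and put
$$r_{jk}=\sqrt{\mu_k(a_j)}\,s(a_j).$$

**Proposition 5.1.** *For small $\delta$, there is such a pseudo-orbit $Z$, within $O(\delta)$ of $K$, leading from $a_1$ to within $O(\delta)$ of $a_*$. It is closed if $p=q$, and it has the following properties.*

1. *All jumps occur at the beginnings of levels. The jump at level $k$ of tower $j$ has size at most $4\theta r_{jk}$.*
2. *For each $i$ and $k$, at most $M$ towers $j$ of the same type, counting $i$ itself, satisfy $|y_{jk}(t')-y_{ik}(t)|\le r_{ik}$ for some $t,t'\in[0,h]$.*
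3. *Let $a_i$ start a tower of length $\ell$, and let $10\le t\le\ell/2$. Let $s'$ be the scale of the tower containing $Z(t')$, or $0$ if there is none. If*
$$|\Phi_1Z(t')-\Phi_{t+1}a_i|=O(s(a_i)+s'),$$
*then $Z(t')$ lies in a tower of the same type, at phase $t+O(\delta)$.*

The rest of this section is devoted to the proof.

### 5.1 The construction

We maintain a finite pseudo-orbit $Z$, the list of the bases of its towers, and a clock $t$. The *error* $E$ is the distance from the end point of $Z$ to $x(t)$. Initially $Z$ is the point $a_1$, the list is empty, and $t=0$.

In each step, extend $Z$ by the semiflow, advancing the clock, until its end point is a base $a'$. Then proceed as follows.

1. Put $\hat a=x(t)$ if $a'$ is full, and $\hat a=a'$ otherwise.

2. Say that a listed base $a$ of the same type *captures* $a'$ if
$$|\Phi_{\ell+\sigma'}a'-\Phi_{\ell+\sigma}a|_a\le s(a)\quad\text{for some }|\sigma|,|\sigma'|\le\sqrt\delta.$$
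If there is such an $a$, delete everything after $a$ from $Z$ and from the list. If there is none, add $a=a'$ to the list and put $\sigma=\sigma'=0$.

3. Put $v=\Phi_{\ell+\sigma'}\hat a-\Phi_{\ell+\sigma}a$. Attach at $a$ a tower of duration $\ell+\sigma$, with the jumps $\psi_k$ given for $v$ by Proposition 3.1(3). Advance the clock by $\ell+\sigma'$.

4. If $a'$ is full and of type 2, apply Lemma 4.2 to the part of $x$ from the present clock time until $\tau^+$ first falls to $L+10$. Add the resulting $\xi$ to $\psi_0$. Extend $Z$ by the shadowing orbit, and advance the clock to the end of that part of $x$. We call this a *passage*.

Lemma 5.2 below shows that $E\le\theta s(a')$ whenever $a'$ is full. Granting this, Lemma 4.3 and Proposition 3.1(1) give
$$|v|_a\le2s(a).\tag{5.1}$$
Linearize along the orbit of $a$ and use Proposition 3.1(3). We find that the tower in item 3 ends within $3e^{-\nu\ell}s(a')$ of $\Phi_{\ell+\sigma'}\hat a$. Note that the linearization error is $o(s(a))$, however small $s(a)$ may be, because all the jumps are $O(s(a))$.

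In item 4, the relevant part of $x$ stays in $\{\tau^-\ge u'-6,\ \tau^+\ge L+9\}$. By (4.3), no base is met during the passage. Here $s(a')\ge\delta e^{-u'}$, so the jumps of $x$ are $o(s(a'))$. By the choice of $L'$, both $|\xi|$ and the error at the end of the passage are at most $\theta\min(s(a),s(a'))$.

By (S), the next visit after the one belonging to a tower has its base after the end of that tower. Thus no visit is skipped.

### 5.2 The error

**Lemma 5.2.** *At every base $a''$ reached in the construction, $E\le\frac12\theta\delta w(a'')+o(\delta)$. At the end of every step, $E=O(\delta)$.*

*Proof.* We use induction on the steps. Each step introduces an error of its own, which we call its residue. The residue is at most $3e^{-\nu L}\delta w(a')$ if there is no passage, and at most $\theta\delta w(a')$ if there is one. A step at a full base removes all earlier errors. Otherwise errors grow at rate at most $\kappa$, and the jumps of $x$ contribute $O(\delta^2)$ in bounded time.

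Count time from $a'$, or from the end of the passage if there is one. We claim that another full base is reached within time $\Delta$, and that each base $a''$ reached up to and including that one satisfies one of the following:

* **(A)** the step at $a'$ had no passage, and the elapsed time is at most $3T$;
* **(B)** $w(a')\le e^{3L-u}$ and $w(a'')\ge e^{-2T}$.

During the time in question, $x$ is within $o(1)$ of one orbit of $K$, and we argue with that orbit. If it leaves $\Omega$ at time $t_e$, then it meets $Y_1$ during $[t_e,t_e+T]$, which provides a full base. Call a visit *late* if it contains a time at least $t_e-1$. Up to that full base, late visits have type 1 and their bases occur after time $t_e-L-6$. At that time $w=1$. By (4.4), these bases satisfy $w(a'')\ge e^{-2T}$.

Suppose first that $a'$ has type 2. Then $w(a')\le e^{-u}$. If $a'$ is full, the passage ends at $\tau^+=L+10+o(1)$. If it is not full, the orbit misses $Y_2$ and leaves $\Omega$ before time $L'+2L+6$. In both cases all later visits are late, by (4.3), and (B) holds.

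Now suppose that $a'$ has type 1. If the orbit meets $K_0$ during $[2L,3L]$, it meets $Y_1$ during $[2L,3L+T]$, and (A) holds. Otherwise, at time $0$,
$$u-2L<\tau^-\le u+T,\qquad \tau^+>3L,$$
where the upper bound comes from (4.3). Thus $w(a')\le e^{3L-u}$. By (4.3), the visits in this stay in $\Omega$ that are not late have their bases before time $T+2L+20\le3T$. These bases satisfy (A).

If the orbit meets $Y_2$ during this stay, one of those bases is full. If it does not, it leaves $\Omega$ before time $T+L'+4L+20$, and the remaining bases satisfy (B). This proves the claim.

Finally, sum the residues present at $a''$. At most $3c_0+1$ of them fall under (A). By (4.4), each of these contributes at most
$$6e^{-\nu L+3(\kappa+1)T}\delta w(a'')=6e^{-L}\delta w(a'').$$
At most $\Delta$ fall under (B), and each contributes at most $3e^{3L+2T+\kappa\Delta-u}\delta w(a'')$. Now apply (4.1) and (4.2). The last assertion follows as well. ∎

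Each step advances the clock by at least $L-1$. The point $x(t_*)=a_*$ is a full base. By (S) and (4.3), no tower or passage begun before time $t_*-2$ lasts until $t_*-2$. The first base met after that occurs at time $t_*+o(1)$. We ignore it, and end $Z$ at clock time $t_*$.

The estimate in Lemma 5.2 bounds the final error by $\theta s(a_*)$. If $p=q$, we close $Z$ by a jump to $a_1$, which we count with the first jump of the first tower.

### 5.3 Proof of Proposition 5.1

Statement 1 follows from (5.1), Proposition 3.1(3), and the bounds on $\xi$ and the closing jump, since $\mu_0\ge1$. It implies that tower $j$ stays within $O(s(a_j))$ of the orbit of $a_j$.

For statement 2, fix $i$ and $k$, and put $a=a_i$ and $s=s(a)$. Lemma 4.3 applies to each tower $j$ being counted. It gives $\sigma_j=t'-t=O(\delta)$. The vector $\xi_j=y_{jk}(h+\sigma_j)-y_{ik}(h)$ has norm at most $e^{\kappa h}r_{ik}$.

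Let $\psi^j_0,\psi^j_1,\dots$ be the jumps made in tower $j$ after $a_j$. Following the orbits to the end of the tower gives
$$\Phi_{\ell+\sigma_j}a_j-y_{ik}(\ell-kh)=A_{k+1}\xi_j-\sum_{l\le k}A_l\psi^j_l+o(s),\tag{5.2}$$
where the operators are those at $a$. By Proposition 3.1(1), (3) and (5.1), the right side has $|\cdot|_a$-norm at most $5s$. By Proposition 3.1(2) and (4.1), it lies within $s/10$ of $V_a$ in that norm.

No base in the final list captures a later one, because deletions only remove a terminal part of the list. Hence the vectors (5.2) are at mutual $|\cdot|_a$-distance at least $0.9s$. Their projections on $V_a$ are $0.7s$-separated in a ball of radius $5s$. Comparison of volumes bounds their number by $16^d=M$.

For statement 3, Lemma 4.3 gives the conclusion if $Z(t')$ lies in a tower. Suppose it does not. Then $s'=0$. The comparison of masses in the proof of Lemma 4.3 shows that the orbit of $Z(t')$ has a visit, of the type of $a_i$, centered at time $\ell+4-t+O(\delta)$.

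If no tower meets the time interval $[t'-t-2,t']$, then $Z$ is a true orbit on that interval and contains a base. That base would have started a tower, a contradiction. If some tower meets the interval, then its visit precedes the one just found by a time between $\ell/2-1$ and $\ell+3$. This contradicts (S). ∎

## 6 Construction of the perturbation

### 6.1 Clusters

Fix a type and a level $k$, and omit $k$ from the notation. For $0\le m\le M$, join two towers $i,j$ of this type if
$$|y_i(t)-y_j(t')|\le\lambda^m\theta\max(r_i,r_j)\quad\text{for some }t,t'\in[0,10m+10].$$
Call the connected components *$m$-classes*. They grow with $m$.

For joined towers, Lemma 4.3 gives $r_j/r_i=1+o(1)$ and $t-t'=O(\delta)$. Put $t_m=10m+11$. If a chain of at most $M$ links connects $i$ to $j$, then (2.1) gives
$$|y_i(t_m)-y_j(t_m+\sigma)|\le2Me^{\kappa h}\lambda^m\theta r_i\quad\text{for some }\sigma=O(\delta).\tag{6.1}$$
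The right side is at most $r_i$. By Proposition 5.1(2), every class therefore has at most $M$ elements.

Within a given $M$-class, the number of $m$-classes is nonincreasing in $m$ and lies between $1$ and $M$. Hence, for some $m<M$, the $m$-classes and the $(m+1)$-classes in it coincide. Call these classes *clusters*. Give them the *index* $m$ and the *radius* $\rho=\lambda^m\theta r$, where $r$ is the largest $r_i$ in the $M$-class.

Suppose that $i$ belongs to a cluster of index $m$ and radius $\rho$, and that $j$ belongs to a different cluster, of radius $\rho'$. Then
$$|y_i(t)-y_j(t')|\ge\tfrac12\lambda\max(\rho,\rho')\qquad(0\le t,t'\le10m+20).\tag{6.2}$$
This holds whether or not the two clusters lie in the same $M$-class.

### 6.2 Removal of the jumps

We form clusters for both types and all levels, and travel along $Z$ from the beginning. On arriving at a level of tower $i$, omit the jump. Let $j$ be the last tower of $Z$ in the corresponding cluster, and let $m$ be the index of that cluster.

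Measure time from the beginning of the level. Let $x^0$ be the $\mathbb R^n$-valued solution that continues the incoming orbit. Let $x^1$ be the solution with segments $x^1_t=y_j(t+\sigma)$, where $\sigma$ is as in (6.1). Put
$$z(t)=x^0(t)+\chi(t-t_m)\big(x^1(t)-x^0(t)\big).$$
Here $\chi$ is a fixed smooth function with values in $[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Then continue along $Z$ from tower $j$.

The result is a $C^1$ function $z$, periodic if $p=q$, which uses each cluster at most once. Its segments stay within $O(\delta)$ of $K$, and they lead from within $O(\delta)$ of $a_1$ to within $O(\delta)$ of $a_*$.

The *defect* $e(t)=\dot z(t)-F(z_t)$ is $C^1$, since the solutions being joined are $C^2$ there. It vanishes outside the union $J$ of the gluing intervals $[t_m,t_m+2]$. By Proposition 5.1(1), (6.1) and (2.1), there is a constant $c$, depending only on $M$ and $\kappa$, with these properties:

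* during the use of a cluster of radius $\rho$, we have $|e|\le c\rho$;
* during that time, $z_t$ lies within $c\rho$, in the norm of $C$, of the point of $Z$ at the same phase in tower $i$, or it is a point of $Z$ in tower $j$.

Differentiating the defect and using the continuity of $DF$ near $K$ also gives $\dot e=o(1)$. We now fix
$$\lambda>4ce^\kappa(1+1/\varepsilon).$$

**Lemma 6.1.** *For small $\delta$, we have $|e(t)-e(t')|\le\varepsilon\|z_t-z_{t'}\|$ for all $t,t'$. If $t\in J$, then $\dot z_t\ne0$, and $z_{t'}\ne z_t$ for $t'\ne t$. In the periodic case, times are taken modulo the period.*

*Proof.* Let $t$ lie in a gluing interval of a cluster of radius $\rho$, and suppose that $\|z_t-z_{t'}\|\le2c\rho/\varepsilon$. Apply $\Phi_1$ to the nearby points of $Z$. By (2.1) and Proposition 5.1(3), the time $t'$ belongs to the same level of a tower of the same type, at a phase differing by $O(\delta)$.

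If its cluster were different, of radius $\rho'$, then (6.2) would give
$$\tfrac12\lambda\max(\rho,\rho')\le e^\kappa(2c\rho/\varepsilon+c\rho+c\rho').$$
This contradicts the choice of $\lambda$. Thus the cluster is the same, and $t'-t=O(\delta)$.

By (S), towers stay a fixed distance away from the equilibria. Near $t$, the function $z$ is $C^1$-close to a solution in $K$. Hence $\|\dot z_t\|\ge c'$ and $\|z_t-z_{t'}\|\ge c'|t-t'|$, with $c'>0$ independent of $\delta$. Since $\dot e=o(1)$, all the assertions follow for such pairs.

For any other pair, we may assume $|e(t)|\ge|e(t')|$ and $t\in J$. Then $|e(t)-e(t')|\le2c\rho\le\varepsilon\|z_t-z_{t'}\|$. ∎

### 6.3 Realization by discrete delays

**Lemma 6.2.** *For small $\delta$, there is $G\in\mathcal X$, of the form in Theorem 1.1, with $G(z_t)=e(t)$ for all $t$ and $\|G\|_{\mathcal X}\le13\sqrt n\,\varepsilon$.*

*Proof.* We treat one component of $e$ at a time, and may assume $|e|\le\varepsilon$. By Lemma 6.1, the normalized differences $(z_t-z_{t'})/\|z_t-z_{t'}\|$ with $t\in J$ form a relatively compact set. Choose a fine grid of delays, and let $\pi\phi=(\phi(-\tau_1),\dots,\phi(-\tau_m))$, with the maximum norm on its range. Then $\pi$ reduces the norms of these differences by at most a factor $2$.

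Put $\gamma(t)=\pi z_t$. The defect defines a $2\varepsilon$-Lipschitz function on the image of $\gamma$. Extend it to the whole space with the same Lipschitz constant and the same bound. Move its values toward $0$ by a small amount, and mollify at a much smaller scale. We obtain a smooth $2\varepsilon$-Lipschitz function $g_0$, with $|g_0|\le\varepsilon$, such that $f=e-g_0\circ\gamma$ vanishes off $J$. The function $f$ is as uniformly small as we wish, and $|\dot f|\le4\varepsilon|\dot\gamma|$.

Cover $\gamma(J)$ by finitely many small balls $O_j$. For each, there are an interval $I_j\supset\gamma^{-1}(O_j)$ and a linear functional $l_j$ of norm $1$ such that
$$l_j\dot\gamma\ge|\dot\gamma|/2>0\ \text{ on }I_j,\qquad l_j(O_j)\subset l_j\gamma(I_j).$$
Define $t_j=(l_j\gamma|_{I_j})^{-1}\circ l_j$ on $O_j$. Choose smooth functions $\chi_j\ge0$ supported in $O_j$, whose sum is at most $1$ and equals $1$ on $\gamma(J)$. Put
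$$g=g_0+\sum_j\chi_j\,(f\circ t_j).$$
Then $g\circ\gamma=e$, and
$$\|Dg\|\le10\varepsilon+\sup|f|\sum_j\|D\chi_j\|.$$
The functions $\chi_j$ do not depend on the approximation. We may therefore arrange $\|Dg\|\le11\varepsilon$ and $|g|\le2\varepsilon$. Take $G=g\circ\pi$. ∎

### 6.4 Proof of Theorem 1.1

Suppose first that $p,q$ satisfy the assumptions of Sections 4 and 5. Then $z$ solves $\dot z=(F+G)(z_t)$. Since $e=O(\delta)$ and $p$ lies on the forward orbit of $a_1$, the solution passes within $O(\delta)$ of $p$.

If $p=q$, it is periodic and nonconstant. Otherwise, its duration tends to infinity, because $a_1$ and $a_*$ lie on different orbits. By (H1), it passes within $o(1)$ of $q$ a bounded time before its end. As $\varepsilon$ was arbitrary, the theorem follows in these cases.

If $q$ lies on the forward orbit of $p$, with $p\neq q$, or if both lie on one critical element, take $G=0$. If $q$ lies on the backward orbit of a noncritical point $p$, then $q$ is chain recurrent. A periodic orbit passing close enough to $q$ also passes near $p$.

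Finally, suppose that $p$ lies on a critical element not containing $q$. Take a compact isolating neighborhood of that element in $K$ which misses $q$. The points where pseudo-orbits from $p$ to $q$ first leave this neighborhood accumulate at a point $p'$. The backward orbit of $p'$ stays in the neighborhood, so $p'$ is noncritical and its backward orbit accumulates at $p$. Moreover, $\Phi_{-t}p'\dashv_Kq$ for large $t$. We may thus replace $p$ by a nearby noncritical point. The same argument for the reversed flow on $K$ applies to $q$. ∎

## 7 Generic equations

We need two lemmas, whose proofs are in the appendix.

**Lemma 7.1.** *Let $\mathcal K\subset C$ be compact. The maps in $\mathcal X$ that coincide near $\mathcal K$ with a polynomial in finitely many bounded linear functionals are dense in $\mathcal X$.*

**Lemma 7.2.** *Let $z$ be a periodic solution of (1.1) with least period greater than $2$. There are arbitrarily small perturbations in $\mathcal X$ for which $z$ is still a solution and has $1$ as an algebraically simple Floquet multiplier.*

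We also use Mallet-Paret's theorem [MP] in the following form. If $F\in\mathcal X$ is smooth with bounded derivatives, then arbitrarily close to $F$ in $\mathcal X$ there are equations all of whose critical elements are hyperbolic.

**Proof of Theorem 1.2.** For an integer $R\ge1$, let $\mathcal K_R$ be the compact set of $R$-Lipschitz functions in $C$ of norm at most $R$. Let $\Lambda_R(F)$ be the union of the complete orbits contained in $\mathcal K_R$. Every compact invariant set lies in some $\Lambda_R(F)$. For each integer $j\ge1$, consider these conditions:

* (a) the equilibria in $\Lambda_R(F)$, and its periodic orbits of period at most $j$, are hyperbolic;
* (b) $\Phi_1\phi\ne\Phi_1\psi$ whenever $\phi,\psi\in\Lambda_R(F)$ and $\|\phi-\psi\|\ge1/j$.

Both conditions are open. This follows from the Arzelà–Ascoli theorem and from the persistence and isolation of hyperbolic critical elements. Both depend only on $F$ near $\mathcal K_R$.

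By Lemma 7.1, we may approximate $F$ by a map that is polynomial near $\mathcal K_R$. To obtain (a), cut off the polynomial smoothly, apply Mallet-Paret's theorem, and add the resulting small perturbation to the approximating map.

The approximating map already satisfies (b), by an analyticity argument that goes back to Nussbaum [N]. If $x$ is a complete solution with segments in $\mathcal K_R$, then $t\mapsto x(\cdot+t)$ solves a polynomial ordinary differential equation in the Banach space of bounded uniformly continuous functions. Hence $x$ is analytic, and is determined by its values on any interval.

The intersection of these open dense sets is a residual set $\mathcal R_0$ on which statement 1 holds.

Now let $V,V',W$ range over the finite unions of members of a countable base of $C$. Let $\mathcal O(V,V',W)$ be the open set of equations having an orbit segment in $W$ from $V$ to $V'$. Let $\mathcal P(V,W)$ be the interior of the set of equations having a nonconstant periodic orbit in $W$ that meets $V$. Remove the boundaries of all these open sets from $\mathcal R_0$. The result is a residual set $\mathcal R$.

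Let $F\in\mathcal R$, $K\subset W$, $p\in V$, $q\in V'$ and $p\dashv_Kq$. By Theorem 1.1, $F$ belongs to the closure of $\mathcal O(V,V',W)$, and hence to that set. This proves statement 3.

If $p=q$ is not on a critical element, Theorem 1.1 gives perturbations with periodic orbits in $W$ that meet $V$. Their least periods tend to infinity as $\varepsilon\to0$. By Lemma 7.2 and the implicit function theorem, a further small perturbation makes such an orbit persistent. Thus $F$ belongs to the closure of $\mathcal P(V,W)$, and hence to that set. Its periodic orbits are hyperbolic by statement 1. This proves statement 2. ∎

## 8 Examples

We use the fact that the $\omega$-limit set of a bounded solution is compact, connected and invariant, and that each of its points is chain recurrent in it [HSZ].

**Example 8.1 (a generic Poincaré–Bendixson property).** Let $F\in\mathcal R$, and suppose that each bounded set contains only finitely many periodic orbits. Then every bounded solution converges to a hyperbolic equilibrium or to a hyperbolic periodic orbit. Indeed, Theorem 1.2 places its $\omega$-limit set in a finite union of critical elements, and that set is connected. Thus, for a generic RFDE in any dimension $n$, any other bounded asymptotic behavior forces infinitely many periodic orbits.

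**Example 8.2 (scalar feedback equations).** Consider
$$\dot x(t)=-ax(t)+f(x(t-1)),\qquad a>0,\tag{8.1}$$
where $f$ is bounded and real analytic. This includes the Mackey–Glass equation with an even exponent. Assume that the equilibria are hyperbolic. Then at least one of the following holds:

* every solution of (8.1) converges to an equilibrium;
* there are arbitrarily $C^1$-small terms $g(x(t-\tau_1),\dots,x(t-\tau_m))$, with $0\le\tau_j\le1$, whose addition to (8.1) gives an equation with a nonconstant periodic solution.

To see this, we may assume that (8.1) has no nonconstant periodic solution, since otherwise $g=0$ will do. Then (H2) holds. All solutions are bounded, and complete bounded solutions are analytic [N], so (H1) holds on each $\omega$-limit set. If a solution does not converge, its $\omega$-limit set contains a chain recurrent point that is not an equilibrium. Modify (8.1) far from this set so that it belongs to $\mathcal X$, and apply Theorem 1.1.

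Smith [S] used Pugh's lemma in this way to deduce global convergence for ordinary differential equations from a robust Bendixson criterion. Anikushin [A] recently obtained convergence in infinite dimensions from bounds on the dimension of the attractor, by a topological argument. Example 8.2 requires hyperbolic equilibria, but applies to any criterion that excludes periodic orbits robustly.

## Appendix

### A.1 Proof of Lemma 7.1

Fix $F$ and $0<\varepsilon<1/16$. Choose $0<\rho<1$ such that $\|DF(\phi+\xi)-DF(\phi)\|<\varepsilon$ for $\phi\in\mathcal K$ and $\|\xi\|\le2\rho$. Below, $c$ denotes constants depending only on $F$ and $n$.

The entries of $DF(\phi)$, for $\phi\in\mathcal K$, form a compact set of measures. They therefore lie in $L^1(\mu)$ for some finite positive measure $\mu$ of full support. Given a continuous partition of unity $(\chi_j)$ on $[-1,0]$, put
$$Q\phi=\sum_j\chi_j\,\frac{\int\chi_j\phi\,d\mu}{\int\chi_j\,d\mu}.$$
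This operator has finite rank and norm $1$, and it is symmetric in $L^2(\mu)$. As the mesh tends to zero, $Q\to I$ strongly on $C$, and $Q^*\to I$ strongly on $L^1(\mu)$. We may thus assume that, on $\mathcal K$,
$$\|Q\phi-\phi\|\le\varepsilon\rho,\qquad \|DF(\phi)Q-DF(\phi)\|\le\varepsilon.$$

Approximate $F$ in the $C^1$ norm on a large ball of the range of $Q$ by a polynomial $P$. Then $R=P\circ Q-F$ satisfies $|R|\le c\varepsilon\rho$ and $\|DR\|\le4\varepsilon$ on the $\rho$-neighborhood of $\mathcal K$.

Let $\chi$ be a smooth function on the range of $Q$, with values in $[0,1]$. We take it equal to $1$ near $Q\mathcal K$, supported within $\rho/4$ of that set, and with $\|D\chi\|\le8/\rho$. Let $\varsigma:\mathbb R^n\to\mathbb R^n$ be smooth, compactly supported, and equal to the identity on the ball of radius $\rho/8$, with $|\varsigma|\le\rho/2$ and $\|D\varsigma\|\le c$. Then
$$\tilde F(\phi)=F(\phi)+\chi(Q\phi)\,R\big(Q\phi+\varsigma\circ(\phi-Q\phi)\big)$$
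equals $P\circ Q$ near $\mathcal K$, and $\|\tilde F-F\|_{\mathcal X}\le c\varepsilon$. ∎

### A.2 Proof of Lemma 7.2

Let $\omega$ be the least period, and let $B$ be the derivative of the Poincaré map at $z_0$. This is a compact operator. It suffices to show that, if $\ker(I-B)\ne0$, an arbitrarily small perturbation preserving $z$ lowers the dimension of this kernel.

Choose $\xi\ne0$ with $B\xi=\xi$, and a functional $l\ne0$ with $lB=l$. Extend $l$ to $C$ by $l(\dot z_0)=0$. Let $\xi_t$ be the solution of the variational equation starting at $\xi$. It is not parallel to $\dot z_t$ for any $t\in[0,\omega]$, since otherwise $B\xi=0$.

For continuous $k:[0,\omega]\to\mathbb R^n$, let $y^k$ solve
$$\dot y=DF(z_t)y_t+k(t),\qquad y_0=0.$$
The functional $k\mapsto l(y^k_\omega)$ has a bounded density. It is nonzero, because every $C^1$ segment is $y^k_\omega$ for some $k$. Choose $t_0\in(0,\omega)$ in its support.

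Choose a linear map $\pi$ of finite rank which embeds the orbit and keeps $\xi_{t_0}$ and $\dot z_{t_0}$ independent. Near $\pi z_{t_0}$, take a $C^1$ function $f$ that vanishes on the image of the orbit and has nonzero derivative along $\pi\xi_{t_0}$. Put $G=(fb)\circ\pi$, where $b$ is a smooth $\mathbb R^n$-valued function supported near $\pi z_{t_0}$. Then $G$ vanishes on the orbit. We can choose $b$ so that $k(t)=DG(z_t)\xi_t$ satisfies $l(y^k_\omega)\ne0$.

For the equation with right side $F+\zeta G$, the operator $B_\zeta$ is analytic in $\zeta$, and $l(\partial_\zeta B_\zeta|_{\zeta=0}\,\xi)\ne0$. Lyapunov–Schmidt reduction of $I-B_\zeta$ therefore gives a square matrix $\zeta M_1+O(\zeta^2)$, of size $\dim\ker(I-B)$, with $M_1\ne0$. For small $\zeta\ne0$, its kernel has smaller dimension. ∎
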